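# Capture of slow kinks in $\varphi^4$-theory

Claude

*Autonomous unpublished manuscript*

## Abstract

Simulations have shown since the 1970s that a kink and an antikink of $\varphi^4$-theory which meet at low speed do not separate again. We prove this for the full field equation. There is a velocity $v_0>0$ below which every widely separated incoming pair collides and stays captured for all time. In particular, the escape windows do not accumulate at zero velocity. The main step is to show that the collision at zero velocity is inelastic: a fixed amount of energy leaves it at positive speed. Otherwise a certain radiation amplitude would have a double pole and would change sign across it, which is impossible. The proof uses neither numerics nor an expansion around an integrable model. The appendices contain the longer derivations.

**Contents.** 1 Introduction · 2 Kink-antikink pairs · 3 Fields without radiation · 4 The radiation amplitude · 5 No return · 6 Discussion · A Appendices

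## 1 Introduction

Collisions of kinks were studied in 1962 by Perring and Skyrme [1], who found that those of the sine-Gordon model emerge unchanged. Kudryavtsev observed in 1975 that $\varphi^4$-theory behaves differently: a slow kink and antikink merge into a long-lived oscillating state, now called a bion [2]. Later simulations found a critical velocity $v_{cr}\simeq0.2598$ above which the pair escapes, and a fractal set of escape windows below it [3,4]. Collective coordinate models reproduce much of this structure [5,6]. The lecture notes of Lizunova and van Wezel [7] review the resulting phase diagram and explain capture by the loss of energy to radiation. All these accounts rest on simulations or on truncations of the field equation.

Rigorous results describe the kinks while they are far apart. Chen and Jendrej constructed multi-kink solutions with distinct velocities [8]. Jendrej, Kowalczyk and Lawrie proved that there is a unique kink-antikink pair with zero asymptotic velocity, and recorded the conjecture that its collision is inelastic [9]. Jendrej and Lawrie showed that this solution governs the approach of all slow pairs, and left the collision itself open [10]. Moutinho treated slow collisions of two repelling kinks in the $\varphi^6$ model, which remain well separated throughout [11].

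For other equations, inelasticity has been proved by Martel and Merle [12,13,14]. Their comparison of exponential tails for the quartic Korteweg–de Vries equation [13], recently extended by a Laplace transform argument [15], is the closest precedent for our method. Theorems forbidding a return to a soliton configuration go back to Nakanishi and Schlag [16], and one for two-bubble wave maps is proved in [17]. The difficulty in $\varphi^4$-theory is that the kinks attract and overlap completely, so that the collision has no small parameter. The subsequent evolution of the bion is also unknown, and one must exclude that it ever reassembles into two kinks.

Here we prove capture without describing either stage. Sec. 2 states the results. Sec. 3 shows that a collision which loses no energy has an exponentially small field outside every cone $|x|\le\sigma t$. Sec. 4 shows that this is impossible, and Sec. 5 deduces capture. Three supporting propositions are proved in appendix A.

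## 2 Kink-antikink pairs

### 2.1 Capture

We consider the equation and conserved energy
$$\varphi_{tt}-\varphi_{xx}+\varphi^3-\varphi=0,\qquad E[\varphi]=\int\Big[\tfrac12\varphi_t^2+\tfrac12\varphi_x^2+\tfrac14(1-\varphi^2)^2\Big]dx. \tag{2.1}$$
A *solution* will mean a finite-energy solution tending to $-1$ as $x\to\pm\infty$. Solutions are global and depend continuously on their data in $H^1\times L^2$. The kink $\tanh(x/\sqrt2)$ has mass $M_K=2\sqrt2/3$.

As in [7], a collision is set up by taking the value and time derivative at $t=0$ of
$$\tanh\frac{x+a-v_{in}t}{\sqrt{2(1-v_{in}^2)}}-\tanh\frac{x-a+v_{in}t}{\sqrt{2(1-v_{in}^2)}}-1. \tag{2.2}$$

**Theorem 1 (capture).** *There are $v_0,a_0,\varepsilon_0>0$ such that, for all $0\le v_{in}\le v_0$ and $a\ge a_0$, the solution with data (2.2) satisfies $\sup_x\varphi(t,x)<1-\varepsilon_0$ for all sufficiently large $t$.*

The vacuum $+1$ between the kinks is thus never restored. By energy conservation, the length of the set where $\varphi>0$ then stays below a fixed constant. This is a consequence of a more general statement, which assumes no symmetry.

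**Theorem 2 (no return).** *For every $\eta>0$ there is $\varepsilon>0$ with the following property. Suppose that $E[\varphi]\le2M_K+\varepsilon$ and that, for some $t_1<t_2$,*
$$\sup_x\varphi(t_1,x)\ge1-\varepsilon,\qquad \sup_x\varphi(t_2,x)\le1-\eta .$$
*Then $\sup_x\varphi(t,x)<1-\varepsilon$ for all $t\ge t_2$.*

### 2.2 Energy and momentum

From now on we write $\varphi(t,x)=2u(\sqrt2\,t,\sqrt2\,x)-1$ and work with $u$. Define
$$Z(u)=u(1-u),\qquad N(u)=3u^2-2u^3,\qquad f(u)=u-N(u)=Z(u)(1-2u).$$
With $\Box=\partial_t^2-\partial_x^2$, the equation of motion becomes
$$(\Box+1)u=N(u). \tag{2.3}$$
It is invariant under $u\mapsto1-u$. The vacua are $0$ and $1$, and the kink is $K(x)=1/(1+e^{-x})$, with mass $M=1/6$.

The energy density, momentum density and pressure are
$$h=\tfrac12(u_t^2+u_x^2+Z^2),\qquad j=-u_tu_x,\qquad p=\tfrac12(u_t^2+u_x^2-Z^2).$$
They satisfy $h_t+j_x=0$, $j_t+p_x=0$ and $|j|,|p|\le h$. We write $E=\int h\,dx$, and $X\lesssim Y$ for $X\le CY$.

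With the superpotential $W(u)=\int_0^u|Z|$, the Bogomolny decomposition about any point $x_0$ is
$$E=2W(u(x_0))+\tfrac12\int u_t^2+\tfrac12\int_{-\infty}^{x_0}(u_x-|Z|)^2+\tfrac12\int_{x_0}^{\infty}(u_x+|Z|)^2. \tag{2.4}$$
Since $|\partial_xW(u)|\le h$, a field with small energy $\mathcal E$ on an interval of length at least one lies within $O(\sqrt{\mathcal E})$ of a single vacuum there.

### 2.3 The threshold solution

Following [10], we measure the distance to an infinitely separated pair at rest by
$$\mathbf d(u)=\inf_{b_1,b_2}\Big(4\|u_t\|_{L^2}^2+4\|u-K(\cdot-b_1)+K(\cdot-b_2)\|_{H^1}^2+e^{-(b_2-b_1)}\Big).$$
We use two known results, stated with time reversed.

**(F1)** [9, Theorem 1]. Up to translations in space and time, there is exactly one solution $u_*$ with $\mathbf d(u_*(t))\to0$ as $t\to-\infty$.

**(F2)** [10, Theorem 3, for two kinks]. Let $\eta_0>0$ be sufficiently small. Suppose that solutions $u_n$ satisfy $\mathbf d(u_n(-t_n))\to0$, $\mathbf d(u_n(t))\le\eta_0$ on $[-t_n,0]$, and $\mathbf d(u_n(0))=\eta_0$. Then, along a subsequence and after spatial translations, their data at $t=0$ converge in $H^1\times L^2$ to those of a translate of $u_*$.

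The theorem in [10] also allows a splitting into two static kinks at diverging distance. That case would give $\mathbf d(u_n(0))\to0$, so it does not occur here.

We call $u_*$ the threshold solution. Its energy is $2M$, so (2.4) gives $u_*\le1$. Equality at a point would force $u_x=|Z|$ to its left, and hence $u\equiv1$ there. Therefore, at all times,
$$u_*<1,\qquad N(u_*)\ge u_*^2\ge0. \tag{2.5}$$

Before the collision, $u_*$ can be continued to complex time. Appendix A.1 proves the following.

**Proposition 3.** *After a translation, $t\mapsto u_*(t,\cdot)\in H^1$ extends holomorphically to a neighbourhood of the half-plane $\operatorname{Re}t\le0$. On this half-plane,*
$$|u_*|+|\partial_tu_*|+|\partial_xu_*|\lesssim\min\Big\{1,\big((1+|t|)e^{-|x|}\big)^{3/4}\Big\}. \tag{2.6}$$
*For real $t\to-\infty$, we have $u_*(t,x)-|t|/(|t|+3^{-1/2}\cosh x)\to0$ uniformly in $x$.*

We fix this translation. Finite speed of propagation then gives
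$$\int_x^\infty h_*(t,y)\,dy\lesssim e^{-3(x-t)/2}\qquad(t\ge0). \tag{2.7}$$

Our central result is that $u_*$ and all nearby solutions lose energy permanently.

**Theorem 4 (inelasticity).** *There are $\sigma,c,T>0$ such that every solution whose data at $t=0$ lie within distance $c$ of those of $u_*$ in $H^1\times L^2$ satisfies*
$$\sup_{x\ge\sigma t}\int_x^\infty j(t,y)\,dy\ge c\qquad\text{for all }t\ge T.$$
*In particular, the region $x\ge\sigma t$ contains energy at least $c$ for all $t\ge T$.*

## 3 Fields without radiation

In Secs. 3 and 4 we assume that Theorem 4 is false. Taking $\sigma=c=1/n$ and $T=n$ gives the following hypothesis.

**(H)** There are solutions $u_n$, whose data converge to those of $u_*$, and times $T_n\to\infty$, such that for every $\sigma>0$
$$\limsup_{n\to\infty}\ \sup_{x\ge\sigma T_n}\int_x^\infty j_n(T_n,y)\,dy\le0.$$

### 3.1 The stress potential

Outgoing energy can only be pulled back by negative pressure. A large field can supply this, but a small field supplies almost none on average. To use this observation, we introduce a stress potential, analogous to the Airy function of plane elasticity. By the conservation laws, every solution has a $C^1$ function $\Psi$ with
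$$\Psi_x=-\int_x^\infty h\,dy,\qquad \Psi_t=\int_x^\infty j\,dy.$$
Thus $\Psi_{xx}=h$, $\Psi_{tx}=-j$ and $\Psi_{tt}=p$. The potential is convex in $x$. Where the energy is small, it is almost convex in other directions too.

Fix an even smooth probability density $k$ supported in $[-1,1]$. For $1\le L\le\ell$ and $|w|\le2$, define an average around $(t,x)$ by
$$\mathcal M\Psi=\frac12\sum_\pm\int k(y)\,\Psi(t\pm\ell,\;x\pm w\ell+Ly)\,dy.$$

**Lemma 5.** *Let $\mathcal E$ be the energy in $[x-5\ell,x+5\ell]$ at time $t$. If $\mathcal E$ is below an absolute constant, then*
$$\mathcal M\Psi-\Psi(t,x)\ge-C\ell^2\,\frac{\mathcal E}{L}\Big(\frac1L+\sqrt{\mathcal E}\Big).$$

*Proof.* At times within $\ell$ of $t$, the energy in $[x-4\ell,x+4\ell]$ is at most $\mathcal E$. By continuity, $u$ stays near one vacuum on this box. Using the symmetry $u\mapsto1-u$, we may assume $|u|\lesssim\sqrt{\mathcal E}$ and $u^2\lesssim h$ there.

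Let $D=\partial_t+w\partial_x$. We have
$$D^2\Psi=p-2wj+w^2h=(u_x+wu_t)^2+\tfrac12(1-w^2)(u_t^2-u_x^2-Z^2),$$
$$\tfrac12\Box(u^2)=u_t^2-u_x^2-Z^2+O(|u|^3),\qquad \Box=D^2-\partial_x\big(2w\partial_t+(1+w^2)\partial_x\big).$$
Therefore, in the sense of distributions,
$$D^2\Big[\Psi-\tfrac14(1-w^2)u^2\Big]=(u_x+wu_t)^2+\partial_x\,O(h)+O(\sqrt{\mathcal E}\,h).$$
Evaluate the bracket at $(t+s,x+ws+Ly)$ and integrate against $k(y)$. For $|s|<\ell$, the resulting function of $s$ has second derivative at least $-C(\mathcal E/L)(L^{-1}+\sqrt{\mathcal E})$.

Now take its second difference with step $\ell$. The terms containing $u^2$ are $O(\mathcal E/L)$, which is within the stated error. Finally, $\int k(y)\Psi(t,x+Ly)\,dy\ge\Psi(t,x)$ by convexity. ∎

### 3.2 Decay in a wedge

A kink or bion appears as a convex corner of $\Psi$, and a slowly varying function cannot touch such a corner from above. A comparison argument, in the manner of viscosity solutions [18], therefore only meets points where Lemma 5 applies.

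**Proposition 6.** *Under (H), for all $\sigma>0$ and $m>0$,*
$$\int_x^\infty h_*(t,y)\,dy\le C_{\sigma,m}(1+x)^{-m}\qquad(x\ge\sigma t\ge0).$$

*Proof.* Fix $\sigma\in(0,1)$ and put $\delta=1/30$. Relabel the initial time as $t_0$, where $t_0$ is large and independent of $n$, and shift the $T_n$ accordingly. The inequality in (H) remains true.

Normalise the potentials by $\Psi_*(t,x)=\int_x^\infty(y-x)h_*\,dy$ and $\Psi_n(t_0,0)=\Psi_*(t_0,0)$. Then $\Psi_n\to\Psi_*$ pointwise. With $C_0$ independent of $t_0$, we have $\Psi_*(t_0,y)\le C_0e^{-y}$ for $y\ge0$, and $\Psi_*(t_0,y)\le C_0(1+|y|)$ for $y\le0$.

Fix $\varepsilon>0$. Since $(\partial_t+\partial_x)\Psi_n\le0$ and $h_n(t_0)\to h_*(t_0)$ in $L^1$, for large $n$ we have
$$\Psi_n(t,x)\le\Psi_*(t_0,x-t+t_0)+\varepsilon t\qquad(t\ge t_0,\ 0\le x\le3t). \tag{3.1}$$
Define the barrier
$$B=6C_0\,t\,e^{-\xi},\qquad \xi=(x-\sigma t)\,t^{\delta-1}.$$
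We claim that, for large $n$,
$$\Psi_n\le B+\varepsilon t\quad\text{on}\quad\{t_0\le t\le T_n,\ \sigma t\le x\le3t\}. \tag{3.2}$$
Suppose instead that $\Psi_n-B-\varepsilon t$ has a positive maximum on this domain at $(t,x)$. Put $\ell=t^{1/2}$ and $L=t^{1/2-2\delta}$.

*Position of the maximum.* On the domain $\xi\le3t^\delta$, so $B\ge6C_0te^{-3t^\delta}$. The first term on the right of (3.1) is

- at most $2C_0t$ everywhere,
- at most $C_0e^{-t}$ if $x\ge2t$,
- at most $C_0e^{-\sigma t+\ell}$ if $t\le t_0+\ell$.

Hence at the maximum $\xi\ge1$, $x<2t$ and $t>t_0+\ell$. The box $|t'-t|\le\ell$, $|x'-x|\le10\ell$ therefore lies in the domain, except possibly for a part with $t'>T_n$.

*Energy near the maximum.* Let $\beta=B_{xx}(t,x)=6C_0t^{2\delta-1}e^{-\xi}$. On the box, $|\nabla^2B|\lesssim\beta$ and $|\nabla^3B|\lesssim\beta t^{\delta-1}$. The second difference of $\Psi_n$ in $x$ with step $10\ell$ equals $\int(10\ell-|y|)_+h_n(t,x+y)\,dy$. By maximality, it is at most the second difference of $B$. The energy in Lemma 5 thus obeys
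$$\mathcal E\lesssim\ell\beta\lesssim t^{2\delta-1/2}. \tag{3.3}$$

*The case $t>T_n-\ell$.* At the maximum, $\partial_t\Psi_n\ge B_t+\varepsilon\ge\varepsilon$. In $\partial_t\Psi_n=\int_x^\infty j_n$, replace the sharp cutoff by a smooth one of width $\ell$. At times within $\ell$ of $t$, this changes the integral by $O(\mathcal E)$, and the smoothed integral has time derivative $O(\mathcal E/\ell)$. Hence
$$\int_x^\infty j_n(T_n,y)\,dy\ge\varepsilon-C\mathcal E.$$
Here $x\ge\sigma t+t^{1-\delta}\ge\sigma T_n$, and $\mathcal E\lesssim T_n^{2\delta-1/2}$. For large $n$ this contradicts (H).

*The case $t\le T_n-\ell$.* Along a curve of constant $\xi$, the barrier is linear in time. The slope of this curve at the maximum is $w=\sigma+(1-\delta)\xi t^{-\delta}\in[0,2]$. Differentiating twice along the curve gives
$$(\partial_t+w\partial_x)^2B=-\delta(1-\delta)\,\xi\,t^{-2\delta}\beta\qquad\text{at }(t,x).$$
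Since $\xi\ge1$, Taylor's formula yields
$$\mathcal MB-B(t,x)\le\ell^2\beta\Big(-\tfrac12\delta(1-\delta)t^{-2\delta}+Ct^{-4\delta}+Ct^{\delta-1/2}\Big).$$
On the other hand, Lemma 5 and (3.3) give
$$\mathcal M\Psi_n-\Psi_n(t,x)\ge-C\ell^2\beta\,t^{3\delta-1/4}.$$
Since $3\delta-\frac14<-2\delta$, for large $t_0$ the average of $\Psi_n-B-\varepsilon t$ exceeds its maximum. This contradiction proves (3.2).

Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\int_{x+1}^\infty h_*\le\Psi_*\le B$ for $\sigma t\le x\le3t$. If $\sigma'>\sigma$, the barrier decays faster than any power of $t$ on $x\ge\sigma't$. The region $x\ge2t$ is covered by (2.7). As $\sigma$ was arbitrary, the proposition follows. ∎

The free equation $(\Box+1)z=0$ has the solutions $e^{\pm\Phi_\zeta}$, where
$$\Phi_\zeta(t,x)=x\cosh\zeta-t\sinh\zeta,\qquad \operatorname{Re}\Phi_{\theta+i\alpha}=\cos\alpha\;\Phi_\theta .$$
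For real rapidity $\zeta$ they are tails of moving kinks, and for $\operatorname{Im}\zeta=\pm\pi/2$ they are plane waves. Because $N$ vanishes to second order, the decay in Proposition 6 improves itself. Appendix A.2 proves the following.

**Proposition 7.** *Under (H), for every sufficiently small $\theta>0$ we have $|u_*|\le C_\theta\,e^{-2\Phi_\theta/3}$ for all $t\ge0$ and all $x$.*

## 4 The radiation amplitude

The amplitude for emitting a plane wave is formally the space-time integral of the source $N(u_*)$ against that wave. We split it into its past and future parts, and continue each in the rapidity:
$$A_\pm(\zeta)=\int_{\pm t>0}\mathcal N(t,\zeta)\,e^{-t\sinh\zeta}\,dt,\qquad \mathcal N(t,\zeta)=\int N(u_*(t,x))\,e^{x\cosh\zeta}\,dx .$$
We work in the rectangle $\mathcal R=\{|\operatorname{Re}\zeta|<\frac12,\ |\operatorname{Im}\zeta|<\frac\pi2\}$, on which $0<\operatorname{Re}\cosh\zeta<\frac54$.

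### 4.1 Past and future

By (2.6), $\mathcal N$ is holomorphic in $\zeta\in\mathcal R$ and in $\operatorname{Re}t<0$, continuous up to $\operatorname{Re}t=0$, and satisfies
$$|\mathcal N(t,\zeta)|\lesssim(1+|t|)^{5/4}. \tag{4.1}$$
So $A_-$ is holomorphic in the left half of $\mathcal R$. For $\pm\operatorname{Im}\zeta>0$, we rotate the path of integration to $t=\mp ir$ with $r>0$. This continues $A_-$ to $\mathcal R\setminus[0,\frac12)$, with
$$|A_-(\zeta)|\lesssim|\operatorname{Im}\zeta|^{-3}. \tag{4.2}$$

For the future, Proposition 7 gives $N(u_*)\lesssim\min\{1,e^{-\frac43(x-t\tanh\theta)}\}$ for all small $\theta>0$. Choosing $\theta<\operatorname{Re}\zeta$ shows that $A_+$ converges absolutely and is holomorphic in the right half of $\mathcal R$.

The equation of motion links the two parts. For $\zeta\in\mathcal R$ with $\operatorname{Re}\cosh\zeta<\frac23$, set
$$J(t)=\int u_*e^{\Phi_\zeta}dx,\qquad I(t)=J'+2J\sinh\zeta=\int(\partial_tu_*+u_*\sinh\zeta)\,e^{\Phi_\zeta}dx.$$
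These integrals converge by (2.6) and (2.7), and $I(0)$ is holomorphic in $\zeta$. Integration by parts in (2.3) gives $I'=\mathcal Ne^{-t\sinh\zeta}$.

Suppose $\pm\operatorname{Re}\zeta>0$ and let $t\to\pm\infty$. Then $J\to0$, by Proposition 7 or (2.6), and $I$ has a limit because $A_\pm$ converges. So $J'$ has a limit too, which must be zero. It follows that
$$A_-=I(0)\quad(\operatorname{Re}\zeta<0),\qquad A_+=-I(0)\quad(\operatorname{Re}\zeta>0).$$
The set $\operatorname{Re}\cosh\zeta<\frac23$ consists of two connected bands, along the top and bottom of $\mathcal R$. By analytic continuation, $A_-=-A_+$ in both right-hand quarters of $\mathcal R$.

There is therefore a single function $A$, holomorphic on $\mathcal R\setminus\{0\}$, which equals $A_-$ on the left half and $-A_+$ on the right half.

### 4.2 The pole at zero rapidity

We first show that the singularity at zero is at most a pole. Take a small real $\zeta_0\ne0$ and put $r=|\zeta_0|/2$. On the circle $|\zeta-\zeta_0|=r$ we have $|(\zeta-\zeta_0)^2-r^2|=2r|\operatorname{Im}\zeta|$. By (4.2) and the maximum principle,
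$$\big|\big((\zeta-\zeta_0)^2-r^2\big)^3A(\zeta)\big|\lesssim r^3$$
inside this circle. So $|A|\lesssim r^{-3}$ for $|\zeta-\zeta_0|\le r/2$. Together with (4.2), this gives $|A(\zeta)|\lesssim|\zeta|^{-3}$ near zero.

The order of the pole is fixed by the incoming kinks. For large negative $t$, Proposition 3 gives $u_*\ge\frac12$ on $\log|t|\le x\le\log|t|+1$. By (2.5), $\mathcal N(t,\zeta)\ge|t|/4$ for such $t$ and real $\zeta$, and $\mathcal N(t,\zeta)\ge0$ for all real $t$ and $\zeta$. Using (4.1) as well, we obtain
$$|\zeta|^{-2}\lesssim A(\zeta)\lesssim|\zeta|^{-9/4}\qquad\text{as }\zeta\to0^-.$$
The pole therefore has order exactly two, with a positive leading coefficient. In particular, $A(\zeta)>0$ for small real $\zeta>0$.

For such $\zeta$, however, (2.5) gives
$$A(\zeta)=-\iint_{t>0}N(u_*)\,e^{\Phi_\zeta}\,dx\,dt\le0.$$
This contradiction refutes (H) and proves Theorem 4. ∎

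## 5 No return

A slow pair has almost no energy to spare, so it cannot recover from the loss in Theorem 4. To make this precise, we first note that along any sequence of fields
$$E\le2M+o(1)\ \text{ and }\ \sup u\ge1-o(1)\quad\Longrightarrow\quad\mathbf d(u)\to0. \tag{5.1}$$
To see this, apply (2.4) at a maximum point $x_0$. The three integrals tend to zero, and $u(x_0)\to1$. Choose $b_1<x_0<b_2$ with $u(b_i)=\frac12$. By Gronwall's inequality, $|b_i-x_0|\to\infty$, and $u$ converges locally in $H^1$ to a kink around $b_1$ and an antikink around $b_2$. These use up the energy $2M$. On the three remaining intervals, $u$ is therefore $H^1$-close to $0$, $1$ and $0$, which proves (5.1). Conversely, $\mathbf d(u)\to0$ implies $\sup u\to1$.

*Proof of Theorem 2.* Suppose the theorem fails for some $\eta$. Then there are solutions $u_n$ with $E\le2M+o(1)$, and times $t_{1,n}<t_{2,n}\le t_{3,n}$, such that $\sup u_n\ge1-o(1)$ at the first and third times and $\sup u_n\le1-\eta/2$ at the second. Thus $\mathbf d\to0$ at $t_{1,n}$ and $t_{3,n}$, while $\mathbf d>\eta_0$ at $t_{2,n}$ for a small fixed $\eta_0$.

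Apply (F2) at the first time after $t_{1,n}$ at which $\mathbf d=\eta_0$. After translations, and along a subsequence, the data of $u_n$ at time zero converge to those of $u_*$, and $t_{3,n}$ is bounded below.

If $t_{3,n}$ had a finite limit point, $u_*$ would reach the value $1$, contrary to (2.5). Hence $t_{3,n}\to\infty$, and Theorem 4 gives
$$c\le\|\partial_tu_n(t_{3,n})\|_{L^2}\,\|\partial_xu_n(t_{3,n})\|_{L^2}.$$
The right-hand side tends to zero because $\mathbf d(u_n(t_{3,n}))\to0$, a contradiction. ∎

It remains to check that the pair (2.2) does collide. Appendix A.3 proves the following.

**Proposition 8.** *There is $\eta_1>0$ such that, for all sufficiently small $v_{in}\ge0$ and large $a$, the solution with data (2.2) satisfies $|1-u(t_2,0)|>\eta_1$ at some time $t_2>0$.*

*Proof of Theorem 1.* As $v_{in}\to0$ and $a\to\infty$, we have $E\to2M$ and $u(0,0)\to1$. The solution is even in $x$. Writing $\bar u=\sup_xu(t_2,x)$, we therefore have
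$$E/2\ge W(\bar u)+\big(W(\bar u)-W(u(t_2,0))\big).$$
If $E\le2M+o(1)$ and $\bar u\ge1-o(1)$, this forces $u(t_2,0)\to1$. By Proposition 8, $\bar u$ is thus below a fixed constant less than $1$, once $v_{in}$ is small and $a$ is large. Theorem 2 now applies with $t_1=0$. ∎

## 6 Discussion

We have shown that the phase diagram of $\varphi^4$ collisions contains a whole interval $[0,v_0]$ of permanent capture. Theorem 4 also establishes the inelasticity conjectured in [9] for this model, in the sense that a fixed amount of energy escapes at positive speed. We do not show that this energy behaves asymptotically as a free wave.

Two examples show why the argument does not prove too much. A single static antikink has a positive source and does not radiate. Its amplitude has a simple pole, which does change sign. The sine-Gordon threshold solution $u=4\arctan(-t/\cosh x)$ gives a double pole and does not radiate either. There the kinks pass through each other into a new vacuum, and the source $u-\sin u$ changes sign at $t=0$. In $\varphi^4$-theory the pole is double and the source keeps its sign.

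Since the proof is by contradiction, it gives no numerical value for $v_0$. It does not address the value of $v_{cr}$, the existence of escape windows, or the eventual decay of the bion.

## A Appendices

### A.1 Complex time

We prove Proposition 3 by constructing a zero-velocity pair that is holomorphic in $\Pi=\{\operatorname{Re}\tau>T\}$, with $T$ large. The construction is a Lyapunov–Schmidt reduction, as in [9], but it uses the ellipticity of the equation along vertical lines. All functions are even in $x$, and $\langle\psi_1,\psi_2\rangle=\int_0^\infty\psi_1\psi_2\,dx$, without complex conjugation.

**The profile.** For $|\rho|$ large and $|\arg\rho|\le2\pi/3$, set
$$Q_\rho=\frac{\rho}{\rho+3^{-1/2}\cosh x},\qquad Z_\rho=Z(Q_\rho).$$
Then $|Q_\rho|\lesssim|\rho|/(|\rho|+\cosh x)$ and $|Z_\rho|\lesssim|\rho|\cosh x/(|\rho|+\cosh x)^2$. Differentiation gives
$$\rho\partial_\rho Q_\rho=Z_\rho,\quad \rho\partial_\rho Z_\rho=f(Q_\rho),\quad \partial_xQ_\rho=-Z_\rho\tanh x,\quad -\partial_x^2Q_\rho+f(Q_\rho)=\tfrac23\rho^{-2}Q_\rho^3. \tag{A.1}$$
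For any polynomial $P$, the third identity implies
$$\langle P(Q_\rho),Z_\rho\rangle=\int_0^1P(u)\,du+O(|\rho|^{-1}). \tag{A.2}$$
The linearised operator is $L_\rho=-\partial_x^2+1-6Z_\rho$. Applying $\rho\partial_\rho$ to the last identity in (A.1) shows that $\|L_\rho Z_\rho\|_{L^2}\lesssim|\rho|^{-2}\log|\rho|$. We lift this approximate zero mode by defining
$$\hat H_\rho\psi=L_\rho\psi+\langle\psi,Z_\rho\rangle Z_\rho .$$

**The resolvent.** We claim that, for $\tau\in\Pi$ and real $\xi$,
$$\|(\xi^2+\hat H_\tau)^{-1}\|_{H^1\to H^1}\lesssim(1+\xi^2)^{-1}. \tag{A.3}$$
For large $\xi$ this follows from a Neumann series. For bounded $\xi$, the operator is Fredholm of index zero from $H^2$ to $L^2$. It is therefore enough to exclude sequences with $|\tau_n|\to\infty$, $\|\psi_n\|_{H^2}=1$ and $(\xi_n^2+\hat H_{\tau_n})\psi_n\to0$ in $L^2$.

Put $y=x-\log(2\sqrt3|\tau_n|)$. Along a subsequence, $\xi_n\to\xi$, $\arg\tau_n\to\vartheta$, and $\psi_n$ converges weakly, as a function of $y$, to some $\psi\in H^2(\mathbb R)$. If $\psi$ were zero, the terms containing $Z_{\tau_n}$ would tend to zero in $L^2$, and then $\psi_n\to0$ in $H^2$. So $\psi\ne0$, and
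$$(\xi^2-\partial_y^2+1-6Y)\psi+Y\int_{\mathbb R}\psi Y=0,\qquad Y=\tfrac14\operatorname{sech}^2\frac{y-i\vartheta}2 .$$
We have $(-\partial_y^2+1-6Y)Y=0$ and $\int Y^2=\frac16$. Pairing the equation with $Y$ therefore gives $\int\psi Y=0$.

With $\kappa=\sqrt{1+\xi^2}$, the solutions of the remaining equation that decay at $+\infty$ are the multiples of
$$e^{-\kappa y}\Big(3\tanh^2\frac{y-i\vartheta}2+6\kappa\tanh\frac{y-i\vartheta}2+4\kappa^2-1\Big).$$
At $-\infty$ the bracket tends to $2(2\kappa-1)(\kappa-1)$. Hence $\kappa=1$ and $\psi$ is a nonzero multiple of $Y$. This contradicts $\int\psi Y=0$ and proves (A.3).

**Two right inverses.** For holomorphic $F:\Pi\to H^1$, let $\|F\|_{\mathcal X}=\sup_\Pi|\tau|^{7/4}\|F(\tau)\|_{H^1}$. Define
$$\mathcal K(\tau,s)=\frac1{2\pi}\int e^{i\xi s}(\xi^2+\hat H_\tau)^{-1}d\xi,\qquad \mathcal G_0F(\tau)=\int_{\mathbb R}\mathcal K(\tau,s)F(\tau+is)\,ds.$$
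By (A.3) and the resolvent identity, $\partial_\tau^m\partial_\xi^l(\xi^2+\hat H_\tau)^{-1}$ has norm $\lesssim|\tau|^{-m}(1+|\xi|)^{-2-l}$. Consequently
$$\|\partial_\tau^m\mathcal K\|+\|\partial_s\partial_\tau^m\mathcal K\|\lesssim|\tau|^{-m}|s|^{-1/2}(1+|s|)^{-4}.$$
Since $|\tau|\le(1+|s|)|\tau+is|$, both $\mathcal G_0$ and $\partial_\tau\mathcal G_0$ are bounded on $\mathcal X$, uniformly in $T$. Using $(-\partial_s^2+\hat H_\tau)\mathcal K=\delta(s)$ and integrating by parts, we find
$$(\partial_\tau^2+\hat H_\tau)\mathcal G_0F=F+\int\big(2i\partial_s\partial_\tau\mathcal K+\partial_\tau^2\mathcal K\big)F(\tau+is)\,ds.$$
The last operator has norm $O(1/T)$. A Neumann series gives an exact right inverse $\mathcal G$ of $\partial_\tau^2+\hat H_\tau$, with the same bounds as $\mathcal G_0$.

For scalar functions, a right inverse of $\partial_\tau^2-2\tau^{-2}$ is
$$\mathcal JF=-\frac13\Big(\tau^2\int_\tau^\infty F(s)\frac{ds}s+\frac1\tau\int_T^\tau F(s)s^2ds\Big).$$
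Put $\|b\|_{\mathcal Y}=\sup_\Pi\sum_{m=0}^2|\tau|^{m+1/2}|\partial_\tau^mb|$. Integrating along the outward ray and along the segment gives $\|\mathcal JF\|_{\mathcal Y}\lesssim\sup_\Pi|\tau|^{5/2}|F|$, uniformly in $T$.

**The fixed point.** We seek $u=Q_\rho+g$, where $\rho=\tau e^{b(\tau)}$. Write $\mathsf a=\log\rho$, and let primes denote total $\tau$-derivatives. By (A.1), the equation of motion reads $g''+L_\rho g+S=0$, with
$$S=\mathsf a''Z_\rho+\mathsf a'^2f(Q_\rho)+\tfrac23\rho^{-2}Q_\rho^3+(6Q_\rho-3)g^2+2g^3.$$
Set
$$\Theta=\langle S,Z_\rho\rangle+\langle g,L_\rho Z_\rho\rangle-2\langle g',Z_\rho'\rangle-\langle g,Z_\rho''\rangle,$$
and consider the system
$$g=-\mathcal G\big[S+(\hat H_\rho-\hat H_\tau)g\big],\qquad b=\mathcal J\big[b''-2\tau^{-2}b-6\Theta\big]. \tag{A.4}$$

On the ball $\|b\|_{\mathcal Y}+\|g\|_{\mathcal X}+\|g'\|_{\mathcal X}\le2$, the first bracket is $O(|\tau|^{-2}\log|\tau|)$ in $H^1$. For the second, apply (A.2) with $\int_0^1Z=\frac16$, $\int_0^1f=0$ and $\int_0^1u^3du=\frac14$. This gives
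$$6\Theta=\mathsf a''+\rho^{-2}+O(|\tau|^{-11/4})=b''-2\tau^{-2}b+O(|\tau|^{-11/4}).$$
The right-hand side of (A.4) is thus a holomorphic map from this ball into a ball of radius $O(T^{-1/4}\log T)$. By Cauchy's estimate, it is a contraction of the unit ball for large $T$. It preserves reality on the real axis, so its fixed point is real there.

At the fixed point, $\Theta=0$ and $g''+L_\rho g+S+\mu Z_\rho=0$, where $\mu=\langle g,Z_\rho\rangle$. Pairing with $Z_\rho$ gives $\mu''+\langle Z_\rho,Z_\rho\rangle\mu=0$. On a line $\tau=r+is$, this becomes $-\partial_s^2\mu+\langle Z_\rho,Z_\rho\rangle\mu=0$, where the coefficient has positive real part and $\mu,\mu'\in L^2(ds)$. Multiplying by $\bar\mu$ and integrating shows that $\mu=0$. So $u$ solves the equation of motion.

For real $\tau\to\infty$ we have $\mathbf d(u)\to0$, as follows from $K(x+y)-K(x-y)=\sinh y/(\cosh y+\cosh x)$ with $\cosh y=\sqrt3\rho$. By (F1), we may take $u_*(t,x)=u(2T-t,x)$. The asymptotic form in Proposition 3 follows.

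**Spatial decay.** On a line $\tau=r+is$, the function $u$ is bounded and solves $\Delta_{s,x}u=f(u)$. For a large constant $C_1$, we have $|u|\le\frac1{10}$ in the region $x>\log|\tau|+C_1$. Kato's inequality gives $\Delta|u|\ge\frac23|u|$ there.

The function $w=|\tau|^{3/4}e^{-3x/4}$ satisfies $\Delta w\le(\frac9{16}+O(T^{-2}))w\le\frac23w$, and is constant on the boundary of the region. The maximum principle for bounded subsolutions of $\Delta-\frac23$ gives $|u|\lesssim w$, uniformly in $r$. Interior elliptic estimates give the same bounds for the first derivatives when $\operatorname{Re}\tau\ge2T$. This proves (2.6). ∎

### A.2 Exponential decay

We prove Proposition 7, writing $u=u_*$.

**Cutting off the field.** Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $\theta_0>0$, set
$$z=\chi(t)\,\chi(x-t\tanh\theta_0)\,u,\qquad F=(\Box+1)z.$$
By Proposition 6, the functions $|u|^{1/2}$, $u_t$ and $u_x$ are integrable on the support of the cutoff, and $u\to0$ at infinity there. Hence $z,F\in L^1(\mathbb R^2)$. Mollifying and integrating by parts then shows that
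$$z=G*F\quad\text{for every bounded fundamental solution }G\text{ of }\Box+1. \tag{A.5}$$

**Fundamental solutions.** Define $G_0$ by its Fourier transform in time. For frequencies $|\omega|<1$ take $e^{-\kappa|x|}/2\kappa$, with $\kappa=\sqrt{1-\omega^2}$. For $|\omega|>1$ take $\mathbf 1_{x<0}\sin(kx)/k$, with $k=\sqrt{\omega^2-1}$.

The first part of $G_0$ is bounded by $\frac14$. For $x<0$, the second equals $\pi^{-1}\int_0^\infty\cos(t\cosh s)\sin(x\sinh s)\,ds$. This is a sum of two integrals of the form $\int\sin(c_1e^s+c_2e^{-s})\,ds$, which are bounded uniformly in $c_1$, $c_2$ and the interval. Indeed, the range where $|c_1|e^s+|c_2|e^{-s}\le1$ contributes at most $2$. Elsewhere van der Corput's lemma applies, with the second derivative if $c_1c_2\ge0$ and with the first if $c_1c_2<0$.

So $G_0$ is a bounded fundamental solution. Its Lorentz boosts $G_\theta$ have the same bound, and
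$$G_\theta=\frac1{4\pi}\int_{-\pi/2}^{\pi/2}e^{-\Phi_{\theta+i\alpha}}d\alpha\qquad\text{where }\Phi_\theta>0. \tag{A.6}$$

For $0<d\le1$ and $L>0$, let $\bar G$ be the average of $G_{\theta'}$ over $\theta'\in[\theta,\theta+2d]$, with weight proportional to $\exp(-L(\theta'-\theta-d)^2/4d)$. We claim that
$$|\bar G|\lesssim e^{-Ld/8}\quad\text{wherever }\Phi_{\theta'}\ge L\text{ for all }\theta'\in[\theta,\theta+2d]. \tag{A.7}$$
To prove this, fix $\alpha$ in (A.6) and deform the $\theta'$-interval into three sides of a rectangle of height $d/2$, downwards if $\alpha\ge0$ and upwards otherwise.

- On the vertical sides, the Gaussian is at most $e^{-3Ld/16}$ and $|e^{-\Phi}|\le1$.
- On the horizontal side, the Gaussian is at most $e^{Ld/16}$ and $|e^{-\Phi}|\le e^{-L\sin(d/2)}\le e^{-Ld/4}$.

Normalising the weight costs a factor $O(1+\sqrt{Ld})$, and (A.7) follows.

**A first exponential rate.** Let $\Omega(\theta,R)=\{t\ge0,\ x-t\tanh\theta\ge R\}$, and let $m(\theta,R)$ be the supremum of $|u|$ on this set. Take $\theta\ge\theta_0$ and $R\ge1$.

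On $\Omega(\theta,R)$, the source $F$ equals $\chi(t)N(u)$ plus terms supported in $0\le t\le1$, which are controlled by (2.7). Therefore
$$\iint_{\Omega(\theta,R)}|F|\lesssim m(\theta,R)^{3/2}+e^{-3R/4}.$$
If $X\in\Omega(\theta+2d,R+L)$ and $X'\in\operatorname{supp}F\setminus\Omega(\theta,R)$, then (A.7) applies at $X-X'$. Using (A.5) with $\bar G$ for $t\ge1$, and (2.7) for $t\le1$, we obtain
$$m(\theta+2d,R+L)\le C\big(m(\theta,R)^{3/2}+e^{-3R/4}+e^{-Ld/8}\big). \tag{A.8}$$

Fix $D\in(0,1]$ and put $q=6/5$, so that $q^2<3/2$. Choose $\Lambda>0$ with $3Ce^{-(3/2-q^2)\Lambda}\le1$. Then choose $R_0\ge1$ with $DR_0\ge600\Lambda$ and $m(\theta_0,R_0)\le e^{-\Lambda}$. For each integer $n\ge0$, we claim that
$$m\big(\theta_0+Dq^{i-n},\,R_0q^{i+n}\big)\le\exp(-\Lambda q^{2i})\qquad(0\le i\le n).$$
This holds for $i=0$ by monotonicity. In the step from $i$ to $i+1$, we have $Ld/8=DR_0q^{2i}/400$ and $R\ge R_0q^{2i}$. Each of the three terms in the bracket of (A.8) is then at most $\exp(-\frac32\Lambda q^{2i})$, which closes the induction.

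Taking $i=n$ shows that $m(\theta_0+D,R)$ decays exponentially in $R$. Since $\theta_0$ and $D$ are arbitrary, for every $\theta>0$ there is $\lambda>0$ such that
$$|u|\lesssim e^{-\lambda\Phi_\theta}\qquad(t\ge0). \tag{A.9}$$

**Improving the rate.** Let $\theta>0$ satisfy $\frac23\cosh\theta<\frac34$, and define $z$ and $F$ with $\theta_0=\theta$. Assume (A.9) and put $\lambda'=\min\{\frac32\lambda,\frac23\}$. Since $|N(u)|\lesssim|u|^{1/2}e^{-3\lambda\Phi_\theta/2}$, and by (2.7), we have $e^{\lambda'\Phi_\theta}F\in L^1$.

The function $\hat F(\zeta)=\iint Fe^{\Phi_\zeta}$, with $\zeta=\theta'+i\alpha$, is therefore continuous on
$$\{\theta'\ge\theta,\ |\alpha|\le\pi/2,\ \cos\alpha\cosh\theta'\le\lambda'\cosh\theta\}$$
and holomorphic in the interior. It vanishes for $\alpha=\pm\pi/2$, because there $e^{\Phi_\zeta}$ is a plane wave solution and $z\in L^1$. Each of the two components of the set borders one of these lines. By Schwarz reflection, $\hat F$ vanishes identically.

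In (A.5) we may thus replace $G_\theta$ by
$$\tilde G=G_\theta-\frac1{4\pi}\int_{|\alpha|\le\pi/2,\ \cos\alpha\le\lambda'}e^{-\Phi_{\theta+i\alpha}}d\alpha,$$
which is a Green's function of Faddeev's type [19]. By (A.6) and the boundedness of $G_\theta$, we have $|\tilde G|\lesssim e^{-\lambda'\Phi_\theta}$ everywhere. Hence
$$|z|\lesssim e^{-\lambda'\Phi_\theta}\,\|e^{\lambda'\Phi_\theta}F\|_{L^1}.$$
At points with $t\ge0$ where $z\ne u$, either $\Phi_\theta$ is bounded above or $t\le1$, and in the latter case (2.7) applies. So (A.9) holds with $\lambda'$ in place of $\lambda$. Finitely many such steps reach the rate $2/3$. ∎

### A.3 The first collision

We prove Proposition 8. The idea is that, as long as the kinks stay apart, the momentum of the right half of the field keeps pointing inwards.

The solution is smooth and even. Put $q=1-u$, $q_0=q(t,0)$, $E_+=E/2$ and $P(t)=\int_0^\infty j\,dx$. The conservation laws give
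$$P'=\tfrac12\big(q_t^2-q^2(1-q)^2\big)\big|_{x=0},\qquad \frac d{dt}\int_0^\infty xh\,dx=P. \tag{A.10}$$
For $|\nu|<1$ and $\gamma=(1-\nu^2)^{-1/2}$, completing squares gives
$$E_+-\nu P-\frac M\gamma=\frac12\int_0^\infty\Big[(u_t+\nu u_x)^2+\Big(\frac{u_x}\gamma+Z\Big)^2\Big]dx-\frac1\gamma\Big(\frac{q_0^2}2-\frac{q_0^3}3\Big). \tag{A.11}$$
We will propagate the condition
$$P\le0,\qquad E_+^2-P^2\le M^2. \tag{A.12}$$

**The initial time.** Write $v=v_{in}$, take $\nu=-v$, and absorb a factor $\sqrt2$ into $a$. The data (2.2) are those of
$$K(\gamma(a-x-vt))-k,\qquad k=K(-\gamma(x+a-vt)).$$
For $x\ge0$, both $u_t$ and $u_x$ are non-positive, so $P(0)\le0$. Direct calculation gives $|u_t-vu_x|\le2v\gamma k$ and $u_x/\gamma+Z=2ku$, with $0\le u\le1$.

Let $k_0=k(0,0)$. Then $q_0=2k_0$, and $\int_0^\infty k^2=(\frac12+o(1))k_0^2$ as $v\to0$ and $a\to\infty$. The right-hand side of (A.11) is therefore at most $(-1+o(1))k_0^2<0$. Since $E_+^2-P^2\le\gamma^2(E_++vP)^2$, condition (A.12) holds at $t=0$.

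**One time step.** We will fix a large $\ell$, and then take $\eta_1$ and $|E_+-M|$ small depending on $\ell$. Suppose, for a contradiction, that $|q_0|\le\eta_1$ for all $t\ge0$. By (A.11) with $\nu=0$, both $u_t$ and $u_x+Z$ are then small in $L^2(0,\infty)$. So $P$ is small, and by Gronwall's inequality so is
$$\|q\|^2=\int_0^\ell(q_t^2+q_x^2+q^2)\,dx.$$

Assume (A.12) at time $t$ and choose $\nu=P/E_+$. The left-hand side of (A.11) equals $(\sqrt{E_+^2-P^2}-M)/\gamma\le0$. Hence
$$\int_0^\ell\big[q_t^2+(q-q_x)^2\big]dx\le q_0^2+o(1)\|q\|^2 .$$
The integral equals $\|q\|^2-q(t,\ell)^2+q_0^2$, so $\|q\|^2\le(1+o(1))\,q(t,\ell)^2$.

On $[0,\ell]$, write $q=c\cosh x+r$ and $r_t=q_t$, with $c=q(t,\ell)/\cosh\ell$. Since $r(\ell)=0$, the cross term vanishes and $\|q\|^2=c^2\sinh\ell\cosh\ell+\|r\|^2$. It follows that
$$\|r\|^2\le c^2\big(e^{-\ell}\cosh\ell+o(1)\big)\le c^2 .$$

Extend the data of $r$ evenly, and by zero for $|x|>\ell$, and evolve them by $(\Box+1)r=0$. The function $\cosh x$ also solves this equation, while $q$ solves (2.3). By finite speed of propagation and Duhamel's formula,
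$$q(t+s,0)=c+r(s,0)+O_\ell(c^2)\qquad(0\le s\le\ell),$$
with the same error bound for the time derivative. Moreover,
$$\int_0^\ell(r^2+r_s^2)(s,0)\,ds\lesssim\sqrt\ell\,\|r\|^2 .$$
Indeed, wave numbers below $\ell^{-1/2}$ contribute $O(\ell^{-1/4}\|r\|)$ pointwise. For the others we use Plancherel's theorem in $s$, where the inverse group velocity is $O(\sqrt\ell)$.

Inserting this into (A.10) gives
$$P(t+\ell)-P(t)=-\tfrac12c^2\ell+O(c^2\ell^{3/4})+O_\ell(|c|^3)\le-\tfrac14c^2\ell,$$
and $|P(t+s)-P(t)|\lesssim c^2\ell$ for $0\le s\le\ell$. In particular, (A.12) holds at time $t+\ell$.

**Conclusion.** By induction, $P(n\ell)$ is non-increasing in $n$. The first step is a strict decrease, since $q>0$ at $t=0$. As $P$ is bounded, the successive values of $c^2$ are summable. So $P(t)$ converges to a negative limit as $t\to\infty$. By (A.10), the non-negative quantity $\int_0^\infty xh\,dx$ would then become negative. This contradiction proves Proposition 8. ∎
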